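\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[margin=2.9cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\title{Non-Asymptotic Borell Inequality on the Hypercube\\ and Its Application to Correlation Distillation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hypercontractivity bounds the probability that two correlated random strings fall into given sets. It gives the right exponent, but leaves an unbounded factor between the upper bound and the best examples. We close this gap by proving that Borell's Gaussian noise stability inequality holds on the hypercube up to an absolute constant, for all sets, dimensions and noise rates, with no condition on influences. In particular, for fixed correlation $\rho$, the largest noise stability of a set of measure $a$ has order $a^{2/(1+\rho)}(\log(1/a))^{-\rho/(1+\rho)}$. We then solve two correlation distillation problems up to absolute constants. We find the best probability with which two parties can extract $k$ common random bits, and we show that majority is optimal when any number of parties extract one bit.
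\end{abstract}

\section{Introduction}

Let $X$ be uniform on $\{-1,1\}^n$, and obtain $Y$ by flipping each coordinate of $X$ independently with probability $\eps=(1-\rho)/2$. Many questions in Boolean analysis and information theory ask how large $\P(X\in A,Y\in B)$ can be when only the sizes of $A$ and $B$ are known. The standard answer is the \emph{small-set expansion theorem} \cite{AG76,KKL88}, a consequence of hypercontractivity \cite{Bon70}. If $A$ has measure $a$, then
\begin{align}\label{eq:sse}
\P(X\in A,\,Y\in A)\le a^{2/(1+\rho)}.
\end{align}
Hamming balls in high dimension show that the exponent is correct. However, they fall short of \eqref{eq:sse} by a factor of order $L^{\rho/(1+\rho)}$, where $L=\log(1/a)$. In Gaussian space, half-spaces are exactly optimal by a theorem of Borell \cite{Bor85}. On the cube Borell's inequality is false, and to our knowledge the true order of the maximum in \eqref{eq:sse} has remained open. We show that Hamming balls give the true order.

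The bound \eqref{eq:sse} is of Chernoff type, since it is the best member of a family of bounds that multiply over coordinates. Zhou and Li \cite{ZL18} found the factor missing from the Chernoff bound in hypothesis testing. They split off the optimal exponential tilt and compared the remainder with its Gaussian counterpart, which gives upper and lower bounds within a constant of each other. Our bounds are of the same kind. Their comparison is the Berry--Esseen theorem for a sum of independent terms, and an arbitrary set comes with no such sum. We compare with Gaussian space one coordinate at a time.

Our application is to \emph{correlation distillation}, in which parties holding noisy copies of a random string try to output the same random value without communicating. Bogdanov and Mossel \cite{BM11} studied two parties who want $k$ bits. Mossel and O'Donnell \cite{MO05} studied $m$ parties who want one bit, and raised the question of the optimality of majority rules. The best upper bounds we know for these problems come from hypercontractivity or its reverse form, and both leave unbounded gaps. Table~\ref{tab:compare} gives the details.

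\begin{table}[h]
\centering
\caption{Earlier results and the present one.}\label{tab:compare}
\begin{tabular}{c|c|c|c}
\hline
paper & problem & influences & gap\\ \hline
\cite{AG76,KKL88} & small sets & arbitrary & $L^{\rho/(1+\rho)}$\\ \hline
\cite{MOO10,DMN16} & noise stability & small & additive error\\ \hline
\cite{MORSS06} & small sets, reverse & arbitrary & $L^{\rho/(1-\rho)}$\\ \hline
\cite{BM11} & two parties, $k$ bits & arbitrary & $\sqrt{k\eps}$\\ \hline
\cite{MORSS06} & $m$ parties, one bit & arbitrary & $m^{o(1)}$\\ \hline
this paper & all of the above & arbitrary & constant\\ \hline
\end{tabular}
\end{table}

Here \emph{gap} is the ratio between the general bound and the best construction, and \emph{influences} records whether single coordinates are required to have little effect on the sets. Our constant is absolute, except in the reverse problem, where it depends on $\rho$.

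The Majority Is Stablest theorem \cite{MOO10} transfers Borell's inequality to sets with small influences. De, Mossel and Neeman \cite{DMN16} reproved it by induction on coordinates, with the Gaussian quadrant probability as a potential. We use that induction. Their one-coordinate inequality has an error term. Our main step identifies a region where it holds with no error at all. Outside that region we use a trivial bound, a device taken from the proof by Bobkov, G\"otze and Houdr\'e \cite{BGH01} of Pinelis's inequality for Rademacher sums \cite{Pin94}.

The paper makes three contributions.
\begin{itemize}
\item[1.] It proves Borell's inequality on the hypercube up to an absolute constant, in a form that covers every increasing convex functional vanishing at zero.
\item[2.] It finds the exact order in the small-set expansion theorem and in its reverse.
\item[3.] It determines the optimal agreement probability in both distillation problems up to absolute constants.
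\end{itemize}

Section~\ref{sec:borell} states the inequality and its consequences for small sets. Section~\ref{sec:distill} treats correlation distillation, and Section~\ref{sec:num} gives a numerical example. The proofs are in Sections~\ref{sec:proofs2} and~\ref{sec:proofs3}.

\section{Non-asymptotic Borell upper and lower bounds}\label{sec:borell}

We first state the general inequality. We then specialize it to small sets and examine Hamming balls in finite dimension.

\subsection{General cases}

Let $\mu$ be the uniform measure on $\{-1,1\}^n$, and let $T_\rho f(z)=\E[f(Y)\mid X=z]$. Write $\phi$ for the standard normal density and $Q(z)=\int_z^\infty\phi$. For standard normal variables $G,G'$ with correlation $\rho\in[-1,1]$, define
\[
J_\rho(a,b)=\P\big(G>Q^{-1}(a),\ G'>Q^{-1}(b)\big),\qquad a,b\in[0,1],
\]
and put $\sigma=\sqrt{1-\rho^2}$. Logarithms are natural. The symbol $\asymp$ means equality up to absolute constant factors, and $\asymp_\rho$ allows the factors to depend on $\rho$.

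\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $n$, all $\rho\in[0,1]$ and all $f,g:\{-1,1\}^n\to[0,1]$ with means $a$ and $b$,
\begin{align}\label{eq:main}
\E[f(X)g(Y)]\le C\,J_\rho(a,b/C).
\end{align}
Consequently,
\[
J_\rho(a,b)\le\sup\P(X\in A,\,Y\in B)\le C\,J_\rho(a,b),
\]
where the supremum is over all $n$ and all sets with $\mu(A)\le a$ and $\mu(B)\le b$.
\end{theorem}

\begin{remark}
The proof gives $C=4/Q(100)$, which we have not tried to reduce. The value $C=1$ is impossible; see Section~\ref{sec:num}. We do not determine the best constant.
\end{remark}

\begin{remark}
The right side of \eqref{eq:main} never exceeds $b$. Thus \eqref{eq:main} is informative even when $J_\rho(a,b)$ is close to $b$, where the bound $CJ_\rho(a,b)$ says nothing. The reverse inequality and the multiparty result both depend on this.
\end{remark}

\begin{corollary}[convex functionals]\label{cor:convex}
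Let $0<\rho<1$, and let $f:\{-1,1\}^n\to[0,1]$ have mean $Q(x)\in(0,1)$. For every continuous, convex, nondecreasing $\psi$ on $[0,1]$ with $\psi(0)=0$,
\[
\E\,\psi(T_\rho f)\le C\,\E\,\psi\Big(Q\Big(\frac{x-\rho G'}{\sigma}\Big)\Big).
\]
\end{corollary}

\begin{proof}
Put $a=Q(x)$ and $u=Q((x-\rho G')/\sigma)=\P(G>x\mid G')$. Fix $\lambda\in[0,1)$, and let $g=1\{T_\rho f>\lambda\}$ have mean $b$. By \eqref{eq:main},
\[
\E(T_\rho f-\lambda)_+\le C\big[J_\rho(a,b/C)-\lambda b/C\big]
=C\,\E\big[(u-\lambda)1\{G'>Q^{-1}(b/C)\}\big]\le C\,\E(u-\lambda)_+.
\]
Every admissible $\psi$ is a uniform limit of nonnegative combinations of the functions $(\,\cdot-\lambda)_+$.
\end{proof}

\subsection{Application to Small-Set Expansion}

When the two sets have the same size, the Gaussian quantity can be replaced by an elementary expression.

\begin{corollary}[small sets]\label{cor:sse}
Let $0<a\le1/2$ and $L=\log(1/a)$. The extrema below are taken over all $n$.
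\begin{itemize}
\item[(a)] Uniformly in $\rho\in[0,1)$,
\begin{align}\label{eq:order}
\sup_{\mu(A)\le a}\P(X\in A,\,Y\in A)\asymp J_\rho(a,a)\asymp
a^{\frac{2}{1+\rho}}\,\frac{L^{\frac{1-\rho}{2(1+\rho)}}}{\sqrt{1+(1-\rho)L}}.
\end{align}
For fixed $\rho$ this has order $a^{2/(1+\rho)}L^{-\rho/(1+\rho)}$.
\item[(b)] For fixed $\rho\in(0,1)$,
\[
\inf_{\mu(A),\,\mu(B)\ge a}\P(X\in A,\,Y\in B)\asymp_\rho a^{2/(1-\rho)}L^{\rho/(1-\rho)}.
\]
\end{itemize}
\end{corollary}

\noindent{\bf Comparison with earlier results.} Part (a) improves \eqref{eq:sse} by an unbounded factor. Part (b) does the same for the lower bound $a^{2/(1-\rho)}$ of \cite{MORSS06}. The strengthened hypercontractive bounds of \cite{KS21,YAC24} give sharp exponents for sets that are exponentially small in $n$. For fixed $a$ and $n\to\infty$ they reduce to \eqref{eq:sse}, so they do not see the logarithmic factor. A different logarithmic gain, for general functions in $L^1$, is the subject of Talagrand's convolution conjecture \cite{EL18,Che25}. We do not use those results.

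\subsection{An Example of Hamming Balls}

The lower bound in Theorem~\ref{thm:main} lets $n$ tend to infinity. The tilting and Berry--Esseen argument of \cite{ZL18} shows that dimension of order $L^2$ is already enough.

\begin{prop}\label{prop:ball}
For each $\rho\in(0,1)$ there is $c_\rho>0$ with the following property. If $0<a\le1/2$ and $n\ge L^2/c_\rho$, then some Hamming ball $A\subset\{-1,1\}^n$ satisfies $\mu(A)\le a$ and $\P(X\in A,Y\in A)\ge c_\rho J_\rho(a,a)$.
\end{prop}

In smaller dimensions the upper bound still holds, but we do not claim that it is attained.

\section{Application to Correlation Distillation}\label{sec:distill}

A distillation protocol partitions the cube into sets of prescribed size. Theorem~\ref{thm:main} therefore bounds its success probability, and simple protocols come within a constant of the bound.

\subsection{Background of Correlation Distillation}

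In the \emph{two-party problem}, Alice sees $X$ and Bob sees $Y$. They output $F_1(X)$ and $F_2(Y)$, and each output must be uniform on a fixed set of size $2^k$. Let $\mathcal A(k,\eps)$ be the supremum of $\P(F_1(X)=F_2(Y))$ over all $n$ and all such maps.

In the \emph{multiparty problem}, each of $m$ parties sees a noisy copy of $X$. Given $X$, the copies are independent and distributed as $Y$. Party $i$ applies a function $f_i:\{-1,1\}^n\to\{0,1\}$ of mean $1/2$. Let $\mathcal M(m,\rho)$ be the supremum, over all $n$ and all such functions, of the probability that the $m$ outputs are equal.

\subsection{Fundamental Limit}

\begin{theorem}[upper bounds]\label{thm:limit}
Let $0<\rho<1$, $k\ge1$ and $m\ge2$. With the constant $C$ of Theorem~\ref{thm:main},
\[
\mathcal A(k,\eps)\le C\,2^kJ_\rho(2^{-k},2^{-k})
\qquad\text{and}\qquad
\mathcal M(m,\rho)\le 2C\,\E\big[Q(-\rho G/\sigma)^m\big].
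\]
\end{theorem}

\subsection{Protocols Achieving the Fundamental Limit}

In the multiparty problem every party uses majority. In the two-party problem both parties run Algorithm~\ref{alg:max}, which is a discrete form of the Gaussian rounding rule of Frieze and Jerrum \cite{FJ97}. Its last $k$ input bits only break ties, so that the output is exactly uniform.

\begin{algorithm}[h]
\caption{Extraction of $k$ bits}\label{alg:max}
\begin{algorithmic}[1]
\State \textbf{Input:} a string of length $MN+k$, where $M=2^k$.
\State Split the first $MN$ coordinates into $M$ blocks of length $N$, indexed by $\mathbb Z_M$.
\State Read the last $k$ coordinates as an element $r\in\mathbb Z_M$.
\State \textbf{Output:} the first index in the order $r,r+1,\dots$ whose block has the largest sum.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:protocol}
Let $0<\rho<1$, $k\ge1$ and $m\ge2$.
\begin{itemize}
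\item[(a)] As $N\to\infty$, the agreement probability of Algorithm~\ref{alg:max} has lower limit at least $\frac1{4e}2^kJ_\rho(2^{-k},2^{-k})$. Hence, uniformly in $k$ and $\eps\in(0,1/2)$,
\[
\mathcal A(k,\eps)\asymp 2^{-k\eps/(1-\eps)}\,\frac{k^{\eps/(2(1-\eps))}}{\sqrt{1+k\eps}}.
\]
\item[(b)] As $n\to\infty$ through odd values, the agreement probability of majority tends to $2\E[Q(-\rho G/\sigma)^m]$. This limit is thus at least $\mathcal M(m,\rho)/C$ for every $m$ and $\rho$. With $\nu=\rho^{-2}-1$,
\[
\mathcal M(m,\rho)\asymp_\rho m^{-\nu}(\log m)^{(\nu-1)/2}.
\]
\end{itemize}
\end{theorem}

\begin{remark}[Comparison with earlier results]\leavevmode
\begin{itemize}
\item[1.] Bogdanov and Mossel \cite{BM11} proved $\mathcal A(k,\eps)\le2^{-k\eps/(1-\eps)}$. For large $k\eps$ they gave a protocol within a factor of order $\sqrt{k\eps}$ of this bound. Part (a) shows that, for fixed $\eps$, the true order lies strictly between their two bounds.
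\item[2.] It was shown in \cite{MORSS06} that $\mathcal M(m,\rho)=m^{-\nu+o(1)}$, with the lower bound given by majority. Part (b) identifies the subpolynomial factor, and its comparison with majority is uniform in the noise rate.
\end{itemize}
\end{remark}

\section{Numerical Illustration}\label{sec:num}

A constant is needed in Theorem~\ref{thm:main}, as a case with closed forms shows. Take $\rho=1/\sqrt2$. Then $Q(-\rho G/\sigma)=Q(-G)$ is uniform on $[0,1]$, so the limit for majority is $2/(m+1)$. If every party outputs its first bit, the agreement probability is $\eps^m+(1-\eps)^m$.
\begin{center}
\begin{tabular}{c|ccccc}
\hline
$m$ & 2 & 3 & 5 & 10 & 20\\ \hline
first bit & 0.750 & 0.625 & 0.453 & 0.205 & 0.042\\
majority, $n\to\infty$ & 0.667 & 0.500 & 0.333 & 0.182 & 0.095\\ \hline
\end{tabular}
\end{center}
The first bit does better when there are few parties. The exact values at $m=5$ are $29/64$ and $1/3$, so any valid constant satisfies $C\ge87/64$.

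\section{Proofs of Section~\ref{sec:borell}}\label{sec:proofs2}

\subsection{Auxiliary lemmas for Theorem~\ref{thm:main}}

Let $H=\phi/Q=-(\log Q)'$. We use the standard estimates
\begin{align}\label{eq:hazard}
H(z)>z\quad(z\in\mathbb R),\qquad \tfrac12\le H(z)\le z+1\quad(z\ge0),\qquad H(z)\le e^{-z^2/2}\quad(z\le0).
\end{align}
For $z,d\ge0$ they give
\begin{align}\label{eq:tail}
e^{-(z+1)d-d^2/2}\le\frac{Q(z+d)}{Q(z)}\le e^{-\max(z,1/2)d},\qquad Q(z)\asymp\frac{e^{-z^2/2}}{1+z}.
\end{align}

Fix $0<\rho<1$ and write $J=J_\rho$. To each point $(a,b)\in(0,1)^2$ attach
\[
x=Q^{-1}(a),\qquad y=Q^{-1}(b),\qquad W=\frac{y-\rho x}{\sigma},\qquad V=\frac{x-\rho y}{\sigma}.
\]
These satisfy
\begin{align}\label{eq:WV}
\sigma x=V+\rho W,\qquad \sigma y=W+\rho V,\qquad (1+\rho)(y-x)=\sigma(W-V).
\end{align}

\begin{lemma}\label{lem:J}
\leavevmode
\begin{itemize}
\item[(a)] The partial derivatives satisfy $J_a=Q(W)$, $J_b=Q(V)$, $J_{aa}<0$, $J_{bb}<0$, and
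\[
J_{ab}=\frac{\phi(W)}{\sigma\phi(y)}=\frac{\phi(V)}{\sigma\phi(x)},\qquad J_{aa}J_{bb}=\rho^2J_{ab}^2.
\]
\item[(b)] We have $ab\le J\le\min(a,b)$, $aJ_a\le J$ and $bJ_b\le J$. The ratio $J/a$ is nonincreasing in $a$, and $J/b$ is nonincreasing in $b$.
\item[(c)] If $a_1+a_2\le1$ and $b_1+b_2\le1$, then $J(a_1,b_1)+J(a_2,b_2)\le J(a_1+a_2,b_1+b_2)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $J_a=\P(G'>y\mid G=x)=Q(W)$, and likewise $J_b=Q(V)$. Differentiating again with $dx/da=-1/\phi(x)$ gives both formulas for $J_{ab}$, as well as
\[
J_{aa}=-\frac{\rho\phi(W)}{\sigma\phi(x)},\qquad J_{bb}=-\frac{\rho\phi(V)}{\sigma\phi(y)}.
\]
This proves (a). Part (b) follows from monotonicity and concavity in each variable, together with $J(0,b)=J(a,0)=0$, $J(1,b)=b$ and $J(a,1)=a$.

For (c) we use Borell's theorem \cite{Bor85} in dimension one: $\P(G\in A,G'\in B)\le J(a,b)$ for Borel sets $A,B\subset\mathbb R$ of Gaussian measures $a,b$. Let $A$ be the union of a right half-line of measure $a_1$ and a left half-line of measure $a_2$. These two half-lines are disjoint. Define $B$ from $b_1,b_2$ in the same way. Then $\P(G\in A,G'\in B)\ge J(a_1,b_1)+J(a_2,b_2)$.
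\end{proof}

The next lemma is the tilting step. For real $w$ and $r$, define
\begin{align}\label{eq:tilt}
N_w(r)=\int_{w-r}^{w+r}\phi=2r\,\phi(w)\int_0^1\chi_w(r\tau)\,d\tau,\qquad \chi_w(u)=\cosh(wu)\,e^{-u^2/2}.
\end{align}
The factor $\cosh(wu)$ is the symmetrized exponential tilt, and $e^{-u^2/2}$ is the Gaussian remainder. The remainder can cause only a limited loss, while a strong tilt produces a larger gain.

\begin{lemma}[Tilting]\label{lem:tilt}
For $0<r<r'$ let $R_w(r,r')=\dfrac{N_w(r')/r'}{N_w(r)/r}$ and $\Delta=r'^2-r^2$.
\begin{itemize}
\item[(a)] For every real $w$, we have $R_w(r,r')\ge1-\Delta/2$.
\item[(b)] If $w\ge11$ and $r'\le3/2$, then $R_w(r,r')\ge1+\Delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\cosh(wu)$ is nondecreasing for $u\ge0$, we have $\chi_w(r'\tau)\ge e^{-\Delta/2}\chi_w(r\tau)$ for $\tau\in[0,1]$. This gives (a).

For (b), the function $w\tanh(wu)$ is concave on $[0,3/2]$. It vanishes at $0$ and exceeds $10.5$ at $3/2$. Hence $(\log\chi_w)'(u)=w\tanh(wu)-u\ge6u$ on this interval, and
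\[
\chi_w(r'\tau)\ge\chi_w(r\tau)\,(1+3\Delta\tau^2).
\]
Both $\chi_w(r\tau)$ and $\tau^2$ increase with $\tau$. Chebyshev's integral inequality gives $\int_0^1\chi_w(r\tau)\tau^2\,d\tau\ge\frac13\int_0^1\chi_w(r\tau)\,d\tau$, which proves (b).
\end{proof}

The last lemma is needed only to make the constant uniform as $\rho\to1$.

\begin{lemma}\label{lem:region}
Suppose $\rho\ge0.99$, $x,y\ge1$ and $J(a,b)\le Q(100)\,a$. Then
\[
\sigma\min(x,y)\ge\frac1{2W}\qquad\text{and}\qquad aJ_a+bJ_b\ge\tfrac72\,ab\,J_{ab}.
\]
\end{lemma}

\begin{proof}
From $Q(W)=J_a\le J/a$ we get $W\ge100$. By Lemma~\ref{lem:J}(a) and \eqref{eq:hazard},
\[
\Theta:=\frac{aJ_a+bJ_b}{abJ_{ab}}=\frac{\sigma H(y)}{H(W)}+\frac{\sigma H(x)}{H(V)}\ge\frac{\sigma y}{H(W)}+\frac{\sigma x}{H(V)}.
\]
We use \eqref{eq:WV} in three ranges of $V$.

If $V\ge0$, then $\sigma x$ and $\sigma y$ are at least $\rho(V+W)$, and
\[
\Theta\ge\rho(V+W)\Big(\frac1{W+1}+\frac1{V+1}\Big)\ge\frac{4\rho(V+W)}{V+W+2}>\frac72.
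\]

If $-W/2\le V<0$, then $\sigma x$ and $\sigma y$ are at least $0.49W$. Since $H(V)\le1$, we get $\Theta\ge49$.

Finally suppose $V<-W/2$. Since $x>0$, we have $|V|<W$, so $d:=y-x$ lies in $(0,2\sigma W)$. Also $b/2\le bJ_b\le J\le Q(100)\,a$. Therefore
\[
3\le\log(a/b)=\int_x^yH\le d(x+d+1).
\]
If $dx<1$, then $d<1$ and the right side is less than $3$. Hence $dx\ge1$, and $\sigma y>\sigma x\ge1/(2W)$. By \eqref{eq:hazard}, $\Theta\ge e^{W^2/8}/(2W)>7/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Put $\delta=Q(100)/4$. The theorem rests on an inequality for a single pair of correlated bits.

\begin{prop}[Two-point inequality]\label{prop:two}
Let $0<\rho<1$ and $a,b\in(0,1)$, and suppose
\[
b\le\delta\qquad\text{and}\qquad J(a,b)\le\delta a.
\]
Then, whenever $|s|\le\min(a,1-a)$ and $|t|\le b$,
\[
F(s,t):=\E\,J(a+sX_1,\,b+tY_1)\le J(a,b).
\]
\end{prop}

\begin{proof}
Write $a_\pm=a\pm s$, $b_\pm=b\pm t$ and $J^{\pm\pm}=J(a_\pm,b_\pm)$, where the first sign refers to $a$. Then
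\begin{align}\label{eq:F}
F(s,t)=\frac{1-\eps}2\,(J^{++}+J^{--})+\frac\eps2\,(J^{+-}+J^{-+}).
\end{align}
We have $F(-s,-t)=F(s,t)$. Since $J_{ab}>0$, we also have $F(s,-t)\le F(s,t)$ for $s,t\ge0$. By continuity it is enough to bound $F$ on each box $[0,s_0]\times[0,t_0]$ with $s_0<\min(a,1-a)$ and $t_0<b$.

Let $(s,t)$ maximize $F$ on such a box. If $s=0$ or $t=0$, concavity in the other variable gives the claim. Assume from now on that $s,t>0$. Either variable can be decreased within the box, so
\[
\partial_sF\ge0\qquad\text{and}\qquad\partial_tF\ge0.
\]

\medskip\noindent{\bf First-order conditions.}
Define $\bar x,\bar y$ and $h,\ell>0$ by
\[
x_\pm:=Q^{-1}(a_\pm)=\bar x\mp\sigma h,\qquad y_\pm:=Q^{-1}(b_\pm)=\bar y\mp\sigma\ell.
\]
Put $w=(\bar y-\rho\bar x)/\sigma$, $v=(\bar x-\rho\bar y)/\sigma$, $\Lambda=(1+\rho)/(1-\rho)$, and
\[
p=\ell-\rho h,\qquad p'=\ell+\rho h,\qquad q=h-\rho\ell,\qquad q'=h+\rho\ell.
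\]
At the corners $++$, $--$, $+-$ and $-+$, the derivative $J_a$ equals $Q(w-p)$, $Q(w+p)$, $Q(w+p')$ and $Q(w-p')$, respectively. The formulas for $J_b$ are symmetric. The two first-order conditions therefore read
\begin{align}\label{eq:foc}
\Lambda N_w(p)\ge N_w(p'),\qquad \Lambda N_v(q)\ge N_v(q').
\end{align}
The right sides are positive. Hence $p,q>0$, that is,
\begin{align}\label{eq:align}
\rho h<\ell<h/\rho.
\end{align}
In the rest of the proof, $W=w-p$ and $V=v-q$ denote the values attached to the corner $(a_+,b_+)$. Lemma~\ref{lem:J}(b) and $b_+\le2b$ give
\begin{align}\label{eq:corner}
Q(W)\le\frac{J^{++}}{a_+}\le\frac{J(a,b_+)}{a}\le\frac{2J(a,b)}a\le2\delta.
\end{align}
Thus $w>W\ge100$. Since $b_+\le2\delta$, we also have $y_+\ge100$.

\medskip\noindent{\bf Case 1: $h\le1/2$.}
We show that this case cannot occur. Direct calculation gives
\[
\Lambda p-p'=\frac{2\rho(\ell-h)}{1-\rho}=q'-\Lambda q,\qquad p'^2-p^2=q'^2-q^2=4\rho h\ell.
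\]
The second condition in \eqref{eq:foc} says $\Lambda q\ge q'R_v(q,q')$. By Lemma~\ref{lem:tilt}(a), $\Lambda q\ge q'(1-2\rho h\ell)$, and so
\begin{align}\label{eq:loss}
\ell-h\le(1-\rho)\,h\ell\,q'.
\end{align}
By \eqref{eq:align}, $q'<2h\le1$. Then \eqref{eq:loss} gives $\ell-h\le\ell/2$, so $\ell\le1$ and $p'\le3/2$.

Lemma~\ref{lem:tilt}(b) now applies to the first condition in \eqref{eq:foc}. It gives $\Lambda p\ge p'(1+4\rho h\ell)$, and so
\begin{align}\label{eq:gain}
\ell-h\ge2(1-\rho)\,h\ell\,p'.
\end{align}
In particular $\ell>h$, and hence $p'-q'=(1-\rho)(\ell-h)>0$. Now \eqref{eq:gain} contradicts \eqref{eq:loss}.

\medskip\noindent{\bf Case 2: $h>1/2$.}
We show that $\rho$ is close to $1$ and that $a_-$ and $b_-$ are negligible. We then bound $F$ directly.

\smallskip\noindent\emph{Step 1: $\rho$ is close to $1$.}
For $r>0$ we have $N_w'(r)\ge\phi(w-r)$ and $N_w(r)\le Q(w-r)$. Hence $(\log N_w)'(r)\ge H(w-r)>w-r$. Since $p'-p=2\rho h>\rho$, \eqref{eq:foc} gives
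\[
\log\Lambda\ge\int_p^{p+\rho}(w-r)\,dr\ge\rho(W-1)\ge99\rho.
\]
The function $\rho^{-1}\log\Lambda$ is increasing in $\rho$ and is less than $6$ at $\rho=0.99$. Therefore $\rho>0.99$. From $\sigma^2\le4/\Lambda$ we get
\[
\sigma W\le2We^{-0.495(W-1)}\le1.
\]
It follows that $x_+=(y_+-\sigma W)/\rho\ge99$. In particular $2a$ and $2b$ are both less than $Q(1)$.

\smallskip\noindent\emph{Step 2: the mixed corners are small.}
Let $Z=\max(W,V)\ge100$. By \eqref{eq:align}, both $2\rho h$ and $2\rho\ell$ exceed $1/2$.

Suppose first that $Z=W$. The interval defining $N_w(p)$ lies to the right of $W$, so $N_w(p)\le2p\,\phi(W)$. The interval defining $N_w(p')$ starts at $W-2\rho h$, so it contains $[W-\frac12,W-\frac14]$. Then \eqref{eq:foc} gives
\[
\Lambda p\ge\frac{\phi(W-1/4)}{8\phi(W)}\ge\frac{e^{Z/4}}9.
\]
If $Z=V$, the same argument gives $\Lambda q\ge e^{Z/4}/9$. Since $\Lambda(p+q)=(1+\rho)(h+\ell)$, in either case \eqref{eq:align} yields
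\[
\min(h,\ell)\ge e^{Z/4}/40.
\]

By \eqref{eq:corner} and Step 1, Lemma~\ref{lem:region} applies at $(a_+,b_+)$. Hence $2\sigma hx_+$ and $2\sigma\ell y_+$ are both at least $e^{Z/4}/(40Z)\ge Z^2$. By \eqref{eq:tail},
\[
J^{-+}\le a_-\le e^{-Z^2}a_+,\qquad J^{+-}\le b_-\le e^{-Z^2}b_+.
\]
On the other hand, Lemma~\ref{lem:J}(b) gives $J^{++}\ge\max(a_+,b_+)\,Q(Z)$, and $Q(Z)\ge10e^{-Z^2}$. Therefore
\begin{align}\label{eq:mixed}
J^{+-}+J^{-+}\le\tfrac15J^{++}\le\tfrac15J(2a,2b).
\end{align}

\smallskip\noindent\emph{Step 3: doubling both measures.}
Let $j(\lambda)=J(\lambda a,\lambda b)$ for $0<\lambda\le2$. By Lemma~\ref{lem:J}(b), $j(2)\le4j(1)\le4\delta a$. By Lemma~\ref{lem:J}(c), $\lfloor2/\lambda\rfloor\,j(\lambda)\le j(2)$, and $\lfloor2/\lambda\rfloor\ge1/\lambda$. Thus $j(\lambda)\le Q(100)\,\lambda a$, and Lemma~\ref{lem:region} applies at every point $(\lambda a,\lambda b)$.

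Evaluate the derivatives of $J$ at that point. Lemma~\ref{lem:J}(a) and the arithmetic--geometric mean inequality give
\[
j''(\lambda)=a^2J_{aa}+2abJ_{ab}+b^2J_{bb}\le2(1-\rho)\,abJ_{ab}=4\eps\,abJ_{ab}.
\]
Lemma~\ref{lem:region} gives $\lambda\,abJ_{ab}\le\frac27j'(\lambda)$. Hence $\lambda j''\le\gamma j'$ with $\gamma=8\eps/7$, which says that $\lambda j'-(1+\gamma)j$ is nonincreasing. This function tends to $0$ as $\lambda\to0$, because $0\le j'\le a+b$. So $\lambda j'\le(1+\gamma)j$, and integration over $[1,2]$ gives
\begin{align}\label{eq:double}
J(2a,2b)\le2^{1+\gamma}J(a,b)\le2e^{0.8\eps}J(a,b).
\end{align}

Finally, Lemma~\ref{lem:J}(c) gives $J^{++}+J^{--}\le J(2a,2b)$. Inserting this, \eqref{eq:mixed} and \eqref{eq:double} into \eqref{eq:F}, we obtain
\[
F(s,t)\le\frac{1-0.8\eps}2\,J(2a,2b)\le(1-0.8\eps)\,e^{0.8\eps}J(a,b)\le J(a,b).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
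For $\rho\in\{0,1\}$ the inequality is immediate. Let $0<\rho<1$ and define
\[
\mathcal B(a,b)=\min\{a,\ \delta^{-1}J(a,\delta b)\},\qquad a,b\in[0,1].
\]
By Lemma~\ref{lem:J}(b), $\mathcal B(a,b)\ge ab$. We claim that, whenever $a\pm s$ and $b\pm t$ lie in $[0,1]$,
\begin{align}\label{eq:bellman}
\E\,\mathcal B(a+sX_1,\,b+tY_1)\le\mathcal B(a,b).
\end{align}
If $s=0$ or $t=0$, this holds because $\mathcal B$ is concave in each variable. Otherwise $a,b\in(0,1)$. If $\mathcal B(a,b)=a$, the left side is at most $\E[a+sX_1]=a$. In the remaining case $J(a,\delta b)<\delta a$ and $\delta b\le\delta$. Then Proposition~\ref{prop:two}, at the point $(a,\delta b)$ with steps $(s,\delta t)$, proves \eqref{eq:bellman}.

Let $a_i=\E[f(X)\mid X_1,\dots,X_i]$ and $b_i=\E[g(Y)\mid Y_1,\dots,Y_i]$. Then $a_i=a_{i-1}+s_iX_i$ and $b_i=b_{i-1}+t_iY_i$, where $s_i$ and $t_i$ depend only on the first $i-1$ pairs $(X_j,Y_j)$. The pair $(X_i,Y_i)$ is independent of those pairs. By \eqref{eq:bellman}, $\mathcal B(a_i,b_i)$ is a supermartingale, so
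\[
\E[f(X)g(Y)]=\E[a_nb_n]\le\E\,\mathcal B(a_n,b_n)\le\mathcal B(a,b)\le\delta^{-1}J(a,\delta b).
\]
This is \eqref{eq:main} with $C=1/\delta$.

The upper bound on the supremum follows because $J$ is nondecreasing. For the lower bound, take sets of the form $\{z:\sum_iz_i>\theta\sqrt n\}$, with $\theta$ slightly above $Q^{-1}(a)$ for $A$ and slightly above $Q^{-1}(b)$ for $B$. Then apply the bivariate central limit theorem.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:sse}}

We first evaluate $J_\rho(a,a)$ for $-1<\rho<1$. The estimate is classical, and we derive it to check its uniformity. Put
\[
x=Q^{-1}(a)\ge0,\qquad x_\rho=x\sqrt{\frac2{1+\rho}},\qquad \kappa=\sqrt{\frac{1-\rho}{1+\rho}}.
\]
Write $\min(G,G')=\frac12(G+G')-\frac12|G-G'|$. The sum and the difference are independent, so
\[
J_\rho(a,a)=\E\,Q(x_\rho+\kappa|D|),\qquad D\sim\mathcal N(0,1).
\]
By \eqref{eq:tail}, this is at most $Q(x_\rho)\,\E e^{-\kappa x_\rho|D|}\le Q(x_\rho)\min\{1,1/(\kappa x_\rho)\}$. The event $|D|\le1/(1+\kappa x_\rho)$ has probability of order $1/(1+\kappa x_\rho)$. On this event, \eqref{eq:tail} gives $Q(x_\rho+\kappa|D|)\ge e^{-1-\kappa-\kappa^2/2}Q(x_\rho)$. Hence
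\begin{align}\label{eq:Jaa}
J_\rho(a,a)\asymp\frac{Q(x_\rho)}{1+\kappa x_\rho}\asymp\frac{\big(a(1+x)\big)^{2/(1+\rho)}}{(1+x)(1+\kappa x)}.
\end{align}
The constants are absolute for $\rho\ge0$, and they depend on $\rho$ for $\rho<0$. Since $(1+x)^2\asymp L$, this gives the second relation in \eqref{eq:order}. The first follows from Theorem~\ref{thm:main}, whose lower bound uses $A=B$ when $a=b$.

For (b), let $a'=\mu(A)$ and $b'=\mu(B)$. Applying \eqref{eq:main} to the complement of $A$ and to $B$ gives
\[
\P(X\in A,Y\in B)\ge b'-CJ_\rho(1-a',b'/C)=CJ_{-\rho}(a',b'/C)\ge CJ_{-\rho}(a/C,a/C).
\]
Two opposite Hamming balls show that the infimum is at most $J_{-\rho}(a,a)$. By \eqref{eq:Jaa}, both bounds have order $a^{2/(1-\rho)}L^{\rho/(1-\rho)}$. \qed

\subsection{Proof of Proposition~\ref{prop:ball}}

Let $S_N$ be a sum of $N$ independent uniform signs. We need Cram\'er's estimate, which we derive in the manner of \cite{ZL18}.

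\begin{lemma}\label{lem:cramer}
If $N$ exceeds an absolute constant and $0\le z\le N^{1/4}$, then $\P(S_N\ge z\sqrt N)\asymp Q(z)$.
\end{lemma}

\begin{proof}
For $z\le1$ this follows from the Berry--Esseen theorem. For $z>1$, choose $\lambda$ with $\tanh\lambda=z/\sqrt N$, and tilt the law of the signs by $e^{\lambda S_N}$. With $T=S_N-z\sqrt N$,
\[
\P(S_N\ge z\sqrt N)=e^{N\log\cosh\lambda-\lambda z\sqrt N}\;\E_\lambda\big[e^{-\lambda T}1\{T\ge0\}\big].
\]
The first factor is $\exp(-z^2/2+O(z^4/N))$. Under the tilted law, $T$ is centered with variance of order $N$, and $\lambda\sqrt N\asymp z$. By the Berry--Esseen theorem, every interval of length $1/\lambda$ has probability $O(1/z)$, and $[0,1/\lambda]$ has probability of order $1/z$. Summing over consecutive intervals shows that the expectation has order $1/z$.
\end{proof}

Let $x=Q^{-1}(a)$ and $\xi=1+x\asymp\sqrt L$. Put $z=x+K/\xi$, and let $A$ be the set of strings with coordinate sum at least $z\sqrt n$. By Lemma~\ref{lem:cramer} and \eqref{eq:tail}, $\mu(A)\le a$ if $K$ is a large absolute constant and $c_\rho$ is small.

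With probability at least $3/4$, the number of flipped coordinates is within $\sqrt n$ of $\eps n$. Condition on such a set of flips, and let $N$ be the number of unflipped coordinates. Then $\sum_iX_i=U+U'$ and $\sum_iY_i=U-U'$, where $U$ and $U'$ are independent sums of $N$ and $n-N$ signs. Both strings lie in $A$ if
\[
|U'|\le\sqrt n/\xi\qquad\text{and}\qquad U\ge(z+1/\xi)\sqrt n.
\]
When $c_\rho$ is small, the Berry--Esseen theorem bounds the probability of the first event below by a constant times $1/\xi$. Since $n\ge\xi^4$, we have $(z+1/\xi)\sqrt{n/N}=x_\rho+O(1/\xi)$. By Lemma~\ref{lem:cramer} and \eqref{eq:tail}, the second event has probability of order $Q(x_\rho)$. Finally, $Q(x_\rho)/\xi\asymp_\rho J_\rho(a,a)$ by \eqref{eq:Jaa}. \qed

\section{Proofs of Section~\ref{sec:distill}}\label{sec:proofs3}

\subsection{Proof of Theorem~\ref{thm:limit}}

For each of the $2^k$ output values, its preimages under $F_1$ and $F_2$ have measure $2^{-k}$. Applying Theorem~\ref{thm:main} to each pair of preimages and summing gives the first bound.

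The agreement probability of $m$ parties is
\[
\E\prod_{i=1}^mT_\rho f_i+\E\prod_{i=1}^mT_\rho(1-f_i).
\]
By H\"older's inequality, each term is at most the largest value of $\E(T_\rho f)^m$ over $[0,1]$-valued $f$ of mean $1/2$. Corollary~\ref{cor:convex} with $x=0$ and $\psi(u)=u^m$ gives the second bound. \qed

\subsection{Proof of Theorem~\ref{thm:protocol}}

\noindent{\bf Two parties.} Shift the blocks cyclically by one place and add $1$ to $r$. This preserves the law of the input and adds $1$ to the output. The output is therefore uniform.

Let $a=1/(2M)$ and $x=Q^{-1}(a)$. For $i\in\mathbb Z_M$, consider the event that the sum of block $i$ exceeds $x\sqrt N$ for both parties, and that no other block sum exceeds $x\sqrt N$ for either party. These $M$ events are disjoint, and each one implies agreement. As $N\to\infty$, the probability of each tends to
\[
J_\rho(a,a)\,\P(G\le x,\,G'\le x)^{M-1}\ge J_\rho(a,a)\,(1-1/M)^{M-1}\ge\frac{J_\rho(1/M,1/M)}{4e}.
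\]
The last step uses Lemma~\ref{lem:J}(b). Summing over $i$ proves the lower bound. The formula for $\mathcal A(k,\eps)$ follows from this bound, Theorem~\ref{thm:limit} and \eqref{eq:order}, since $1+\rho=2(1-\eps)$.

\medskip\noindent{\bf Many parties.} The normalized coordinate sums of the $m$ copies converge jointly to $(\rho G+\sigma G_i)_{i\le m}$, where $G,G_1,\dots,G_m$ are independent standard normal variables. These limits all have the same sign with probability $2\E(1-U)^m$, where $U=Q(\rho G/\sigma)$. This is the stated limit for majority. By Theorem~\ref{thm:limit}, it is at least $\mathcal M(m,\rho)/C$.

It remains to estimate the limit. For $0<u\le1/2$, \eqref{eq:tail} gives
\[
\P(U\le u)=Q\big(\sqrt\nu\,Q^{-1}(u)\big)\asymp_\rho u^\nu\big(\log(1/u)\big)^{(\nu-1)/2}.
\]
It follows that $\P(U\le j/m)=O_\rho(j^{\nu+1})\,\P(U\le1/m)$ for all $j\ge1$. We also have
\[
\tfrac14\,\P(U\le1/m)\le\E(1-U)^m\le\sum_{j\ge1}e^{-(j-1)}\,\P(U\le j/m).
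\]
Therefore $\E(1-U)^m\asymp_\rho\P(U\le1/m)\asymp_\rho m^{-\nu}(\log m)^{(\nu-1)/2}$. \qed

\end{document}
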